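\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\calI}{{\mathcal I}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calT}{{\mathcal T}}
\newcommand{\calV}{{\mathcal V}}
\newcommand{\frakM}{{\mathfrak M}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[Dimension of the moduli space of bundles]
{The dimension of the moduli space of stable rank $2$ bundles on $\PP^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
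\subjclass[2020]{Primary 14D20; Secondary 14J60, 14F06}

\begin{abstract}
Let $\frakM(e,n)$ be the moduli space of stable rank $2$ vector bundles on
$\PP^3$ with $c_1=e$ and $c_2=n$, in characteristic $0$.
Each of its tangent spaces has dimension at most $\frac34 n^2+O(n)$.
For large $m$, the spaces $\frakM(0,2m-1)$, $\frakM(0,2m)$, and
$\frakM(-1,2m)$ have dimension exactly $3m^2+4m+1$, $3m^2+4m+8$, and
$3m^2+7m+2$, respectively. In each case only one irreducible component has
this dimension. Its general member is obtained from a split bundle or a null
correlation bundle by two elementary transformations along the same plane.
\end{abstract}

\maketitle

\section{The moduli space of stable bundles}
\label{S:moduli}

We work over an algebraically closed field $k$ of characteristic $0$.
A \defi{bundle} is a locally free coherent sheaf, and $\calV_X$ denotes the
restriction of a sheaf $\calV$ to a subscheme $X$.
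All implied constants are absolute.

After a twist, a rank $2$ bundle $E$ on $\PP^3$ has $c_1(E)=e\in\{0,-1\}$.
It is then \defi{stable} if and only if $H^0(E)=0$.
The stable bundles with $c_1=e$ and $c_2=n$ have a quasi-projective moduli
space $\frakM(e,n)$, which is nonempty exactly when $n\ge1$ and $en$ is even.
We would like to know its dimension. Theorem~\ref{T:main} gives the answer for
all sufficiently large $n$.

Throughout, $E$ denotes a bundle in $\frakM(e,n)$, and $G\simeq (S^2E)(-e)$ is
its bundle of traceless endomorphisms. Thus $E^\vee\simeq E(-e)$ and
$G^\vee\simeq G$. The tangent space of $\frakM(e,n)$ at $E$ is $H^1(G)$.
Since $H^0(G)=H^3(G)=0$, Riemann--Roch and Serre duality give
\begin{equation}
\label{E:tangent}
  h^1(G)=8n+2e-3+h^1(G(-4)).
\end{equation}

\begin{remark}
The problem of finding the components of $\frakM(e,n)$ and their dimensions
goes back to \cite{Har78,Har79}. It has been solved for a few small $n$:
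see \cite{Har78,ES,Chang,AJTT} for $e=0$ and $n\le5$, and \cite{HS,BM} for
$e=-1$ and $n\le4$. Families exceeding the expected dimension $8n+2e-3$
appear already in \cite{BH}. Hartshorne \cite[\S9]{Har80} showed that the
bundles of maximal spectrum in $\frakM(0,2m-1)$ form a family of dimension
$3m^2+4m+1$. This family and its analogue in $\frakM(-1,2m)$ are among the
components constructed by Ein \cite{Ein}. So two of our three lower bounds are
old. The main point here is the matching upper bound. As far as we know, even
the leading term of $\dim\frakM(e,n)$ had not been determined.
\end{remark}

We will use the following known facts.
\begin{enumerate}
\item[(F1)]
A semistable rank $2$ bundle with $c_1=e$ on $\PP^2$ or $\PP^3$ restricts to
$\OO\oplus\OO(e)$ on a general line (Grauert--M\"ulich; see \cite{OSS}).
\item[(F2)]
For each $c$, the rank $2$ reflexive sheaves $F$ on $\PP^3$ with $c_1(F)=e$,
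$c_2(F)\le c$, and $H^0(F(-1))=0$ form a bounded family \cite{Mar}.
\item[(F3)]
Let $F$ be a rank $2$ reflexive sheaf on $\PP^3$ with $c_1(F)=e$ and
$H^0(F(-1))=0$. If $H^0(F)\neq0$, there is an exact sequence
$0\to\OO\to F\to\calI_Y(e)\to0$, where $Y$ is empty or a Cohen--Macaulay
curve, of degree $c_2(F)$. If $H^0(F)=0$, then $c_2(F)\ge1$; if moreover $e=0$
and $c_2(F)=1$, then $F$ is a null correlation bundle. The null correlation
bundles form an irreducible family of dimension $5$.
See \cite{Har80} and \cite{OSS}.
\end{enumerate}

\section{Restriction to a plane}
\label{S:restriction}

\begin{definition}
A bundle $\calV$ on $\PP^2$ or $\PP^3$ is \defi{moderate} if
$H^0(\calV_L(-2))=0$ for a general line $L$.
\end{definition}

A moderate bundle satisfies $H^0(\calV(i))=0$ for $i\le-2$.
By (F1), the bundles $E$ and $G$ are moderate, and so are their restrictions
to a general plane.

\subsection{Growth of subspaces}

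In this subsection $\calV$ is a moderate bundle on $\PP^2$, the ring $S$ is
the homogeneous coordinate ring of $\PP^2$, and $M_i:=H^1(\calV(i))$.
Multiplication by a general linear form $M_{i-1}\to M_i$ is injective for
$i\le-2$.

\begin{lemma}
\label{L:coprime}
If $\xi\in M_i$ is killed by coprime forms $f$ and $g$, and
$i+\deg f+\deg g\le-2$, then $\xi=0$.
\end{lemma}

\begin{proof}
Let $C$ be the curve $f=0$. Then $\xi$ is the coboundary of a section $\sigma$
of $\calV_C(i+\deg f)$. The coboundary of $g\sigma$ vanishes, so $g\sigma$
lifts to $H^0(\calV(i+\deg f+\deg g))=0$. Since $g$ is not a zero divisor on
$\OO_C$, we get $\sigma=0$.
\end{proof}

For a subspace $V\subseteq M_i$, define $\phi(V):=\dim S_1V-\dim V$.

\begin{lemma}
\label{L:growth}
Let $V$ be a nonzero subspace of $M_i$.
\begin{enumerate}
\item[(a)] If $i\le-4$, then $\phi(V)\ge1$.
\item[(b)] If $i\le-6$, $\dim V\ge2$, and $\phi(V)\le2$, then some nonzero
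quadratic form kills $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $y,u,w$ be a general basis of $S_1$. If $\phi(V)\le0$, then
$S_1V=yV$, so $y^{-1}u$ and $y^{-1}w$ are endomorphisms of $V$. They commute,
because $y^2$ is injective on $V$. A common eigenvector is killed by two
independent linear forms, contradicting Lemma~\ref{L:coprime}.

(b) For any form $f$, multiplication by $f$ maps $S_1V$ onto $S_1fV$ and kills
$S_1(V\cap\ker f)$. Hence
\begin{equation}
\label{E:superadditive}
  \phi(V)\ge\phi(V\cap\ker f)+\phi(fV).
\end{equation}
We also use Hopf's lemma: if $A\times B\to C$ is a bilinear map of nonzero
finite-dimensional $k$-vector spaces with no zero divisors, then
$\dim C\ge\dim A+\dim B-1$.

Suppose that a linear form $\ell\ne0$ kills a nonzero element of $V$. By (a)
and \eqref{E:superadditive}, $\phi(\ell V)\le1$. If $\ell V\neq0$, then Hopf's
lemma gives a linear form $\ell'\neq0$ killing a nonzero element of $\ell V$.
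In the same way $\phi(\ell'\ell V)\le0$, so $\ell'\ell V=0$ by (a).

We may therefore assume that all nonzero linear forms are injective on $V$.
By Hopf's lemma, $\phi\ge2$ on every nonzero subspace of $V$. If a quadratic
form $f\ne0$ kills a nonzero element of $V$, then \eqref{E:superadditive}
gives $\phi(fV)\le0$, so $fV=0$.

It remains to exclude the case in which all nonzero quadratic forms are
injective on $V$. Let $v=\dim V$. Then $\dim S_1V=v+2$, and
$\dim S_2V\ge v+5$ by Hopf's lemma. Let $y,u\in S_1$ be nonzero.
If $yV+uV=S_1V$, then $S_2V=yS_1V+uS_1V$; both summands contain $yuV$, so
$\dim S_2V\le2(v+2)-v$, which is false. Thus the $v$-dimensional spaces $yV$
together span a space of dimension $v+2$, while any two span a space of
dimension at most $v+1$.

Choose three of them, $A,B,C$, spanning $S_1V$. A member of the family that is
not contained in $A+B$ meets $A$ and $B$ in the same hyperplane, so it
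contains $U:=A\cap B$. In particular $U=A\cap C=B\cap C$. The spaces $A+B$,
$A+C$, $B+C$ intersect in $U$, so no member lies in all three. Hence every
$yV$ contains $U$, which has dimension $v-1>0$. For $0\ne\xi\in U$, the map
$y\mapsto y^{-1}\xi$ is a nonzero morphism $S_1-\{0\}\to V$ that is
homogeneous of degree $-1$. There is no such morphism.
\end{proof}

\begin{remark}
Part (a) is essentially the argument behind the connectedness of the spectrum
\cite{BE,Har80}. For the cohomology of $E$ itself, Hartshorne \cite{Har82}
showed that growth by $1$ forces an unstable plane; see also \cite{Coanda} for
further restrictions on spectra with small multiplicities. We will apply
Lemma~\ref{L:growth} to $G$, and the constant $3/4$ depends on understanding
growth by $2$.
\end{remark}

\subsection{From a general plane to $\PP^3$}

Let $R=k[x_0,\ldots,x_3]$. Let $\calV$ be a moderate bundle on $\PP^3$, and
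let $P=\bigoplus_i H^1(\calV(i))$. If $H$ is a general plane, with equation
$x$, then $P/xP$ is the image of $P$ in $\bigoplus_i H^1(\calV_H(i))$, and
$x\colon P_{i-1}\to P_i$ is injective for $i\le-2$.
The next lemma is in the spirit of the lifting theorems for space curves
\cite{Laudal,Strano}.

\begin{lemma}
\label{L:lifting}
Let $U$ be a subspace of $P_i$, where $i\le-8$. Suppose that for general $H$,
a nonzero quadratic form on $H$ kills the image of $U$ in $P/xP$.
Then a nonzero quadratic form in $R$ kills $U$.
\end{lemma}

\begin{proof}
Extend scalars to $K=k(t_0,\ldots,t_3)$, and take $x=\sum t_rx_r$. It suffices
to find a nonzero form of degree at most $2$ over $K$ that kills $U$.
Choose a form $f\notin(x)$ of minimal degree with $fU\subseteq xP$; then
$\deg f\le2$.

If $h$ is a form of degree at most $3$ with $hU\subseteq xP$, then
$h\in(f,x)$. Indeed, by Lemma~\ref{L:coprime} the greatest common divisor of
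$f$ and $h$ in $R/xR$ also kills the image of $U$, and $\deg f$ is minimal.

Suppose that $fU\subseteq x^lP$ for some $l\ge1$. We will find a form $g$ of
degree $\deg f-l$ (so $g=0$ if $l>\deg f$) such that
$(f-x^lg)U\subseteq x^{l+1}P$. This will finish the proof by induction, since
$P$ vanishes in very negative degrees.

For $\xi$ in the $k$-vector space $U$, write $f\xi=x^l\eta$. Given a linear
form $w$ over $k$, let $\partial$ be the derivation of $K/k$ with
$\partial x=w$. Then
\[
  (\partial f)\,\xi=l\,x^{l-1}w\eta+x^l\,\partial\eta.
\]
So $(\partial f)U\subseteq x^{l-1}P$. Applying the second paragraph $l-1$
times, and cancelling a factor $x$ each time, we obtain
$\partial f=\alpha f+l\,x^{l-1}g_w$ with $\alpha\in K$ and a form $g_w$.
Therefore
\[
  g_w\xi\equiv w\eta\pmod{xP}\qquad\text{for all }\xi\in U.
\]
Choose $w,w'$ general. The form $w'g_w-wg_{w'}$ has degree at most $3$ and
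maps $U$ into $xP$, so it lies in $(f,x)$. Either $R/(f,x)=0$, or $w,w'$ is a
regular sequence on this ring. In both cases there is a form $g$ with
$g_w\equiv wg$ and $g_{w'}\equiv w'g$ modulo $(f,x)$. Now $w$ and $w'$ kill
the class of $\eta-g\xi$ in $P/xP$, so this class vanishes by
Lemma~\ref{L:coprime}. Thus $(f-x^lg)\xi\in x^{l+1}P$.
\end{proof}

\begin{definition}
For a general plane $H$, let $\nu_j$ be the rank of
$H^1(E(-j))\to H^1(E_H(-j))$, and let $q_j$ be the rank of
$H^1(G(-j))\to H^1(G_H(-j))$.
\end{definition}

For $j\ge2$, both sequences are nonincreasing, and
$q_j=h^1(G(-j))-h^1(G(-j-1))$. So \eqref{E:tangent} becomes
\begin{equation}
\label{E:sum}
  h^1(G)=8n+2e-3+\sum_{j\ge4}q_j.
\end{equation}

\begin{lemma}
\label{L:duality}
The cokernel of $H^1(E(i))\to H^1(E_H(i))$ has dimension $\nu_{i+3+e}$.
Moreover $\nu_2\le n/2$ and $q_2\le2n+1$.
\end{lemma}

\begin{proof}
The cokernel equals the kernel of $x\colon H^2(E(i-1))\to H^2(E(i))$, which is
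dual to the cokernel of $x\colon H^1(E(-i-4-e))\to H^1(E(-i-3-e))$.
This proves the first claim. For $i=-1$ it gives
$\nu_1+\nu_{2+e}=h^1(E_H(-1))=n$. Also $\nu_2\le\nu_1$, since $H^0(E_L(-1))=0$
on a general line $L$. The same reasoning for $G$, with $h^0(G_L(-1))\le1$,
gives $q_1+q_2=h^1(G_H(-1))\le4n+1$ and $q_2\le q_1+1$.
\end{proof}

\section{Unstable planes}
\label{S:planes}

\begin{definition}
The \defi{order} of a plane $\Pi$ is the integer $a\ge0$ such that
$E_L\simeq\OO(a)\oplus\OO(e-a)$ for a general line $L\subset\Pi$.
Let $a(E)$ be the largest order of a plane.
\end{definition}

Suppose that $\Pi$ has order $a\ge1$. By (F1), $E_\Pi$ is not semistable, so
there is an exact sequence
\begin{equation}
\label{E:unstable}
  0\to\OO_\Pi(a)\to E_\Pi\to\calI_W(e-a)\to0,
\end{equation}
where $W\subset\Pi$ is finite, of length $n+a(a-e)$. (Ideal sheaves of finite
schemes are always taken in $\OO_\Pi$.)

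\begin{lemma}
\label{L:order}
If a plane has order $a\ge1$, then $\nu_j\ge a+2-j$ for all $j\ge2$.
In particular, $a(E)\le n/2$.
If two distinct planes have orders $a_1$ and $a_2$, then
$a_1+a_2\le n/2+4$.
\end{lemma}

\begin{proof}
Let $L=\Pi\cap H$. The composition
$H^0(\OO_\Pi(a+1-j))\to H^1(E(-j))\to H^1(E_H(-j))$ is also the surjection
onto $H^0(\OO_L(a+1-j))$ followed by a coboundary map, which is injective
because $H^0(E_H(1-j))=0$. This bounds $\nu_j$. The image is killed by the
equation of $L$. So for $j=4$ the images coming from two planes meet only in
$0$, by Lemma~\ref{L:coprime}. Now use $\nu_4\le\nu_2\le n/2$.
\end{proof}

We next apply the reduction step of \cite[\S9]{Har80} twice. We use the
equation of $\Pi$ to regard $\calV(-1)$ as a subsheaf of $\calV$, for any
torsion-free sheaf $\calV$. Let $E'$ be the kernel of $E\to\calI_W(e-a)$.
Then $E'/E(-1)\simeq\OO_\Pi(a)$, so there is an exact sequence
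\[
  0\to\calI_W(e-a-1)\to E'_\Pi\to\OO_\Pi(a)\to0.
\]
Its pushout along $\calI_W\subseteq\OO_\Pi$ is an extension of line bundles on
$\PP^2$, so it splits:
\begin{equation}
\label{E:split}
  (E'_\Pi)^{\vee\vee}\simeq\OO_\Pi(a)\oplus\OO_\Pi(e-a-1).
\end{equation}
The second projection is unique up to a scalar. Let $E''$ be the kernel of the
resulting map $E'\to\OO_\Pi(e-a-1)$, and let $F:=E''(1)$.
The sheaves $E'$ and $E''$ are reflexive, since each is the kernel of a map
from a reflexive sheaf to a torsion-free $\OO_\Pi$-module. A computation on a
general plane gives $c_2(E')=n-a$ and $c_2(E'')=n-2a$. Thus
\begin{equation}
\label{E:F}
  c_1(F)=e,\qquad c_2(F)=n-2a+e-1,\qquad H^0(F(-1))=0.
\end{equation}

The process can be reversed. The subsheaves $E'/E''\subset F_\Pi$ and
$E/E'\subset E'_\Pi(1)$ determine, up to scalars, sections with finitely many
zeros
\[
  \tau\in H^0\bigl((F_\Pi)^{\vee\vee}(a+1-e)\bigr),\qquad
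  \tau'\in H^0\bigl((E'_\Pi)^{\vee\vee}(a+1-e)\bigr).
\]
Outside a finite set, $E'$ is the preimage in $F$ of the line subbundle
defined by $\tau$, and $E$ is the preimage in $E'(1)$ of the line subbundle
defined by $\tau'$. Since $E'$ and $E$ are reflexive, the data
$(F,\Pi,[\tau],[\tau'])$ determine $E$. By \eqref{E:split}, the class
$[\tau']$ lies in a projective space of dimension $\binom{2a+3-e}{2}$.
An automorphism of $F$ fixing $[\tau]$ and $[\tau']$ induces an automorphism
of $E$, so it is a scalar.

Suppose that $(F,\Pi)$ ranges over a $p$-dimensional family on which
$\dim\Aut F$ and $h:=h^0((F_\Pi)^{\vee\vee}(a+1-e))$ are constant. After
stratifying the parameter spaces, we may assume that these constructions
commute with base change. It follows that the corresponding bundles $E$ form a
constructible subset of $\frakM(e,n)$ of dimension at most
\begin{equation}
\label{E:count}
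  p-\dim\Aut F+h+\binom{2a+3-e}{2}.
\end{equation}

\section{Dimension: lower bound}
\label{S:lower}

From now on, $m:=\lceil n/2\rceil$. By (F3), the sheaf in \eqref{E:F} has
$c_2(F)\ge0$, so $a(E)\le m-1$. Define $d(e,n)$ by the last column of the
following table.
\begin{center}
\begin{tabular}{c|cccc|c}
$(e,n)$ & $F$ & $p$ & $\dim\Aut F$ & $h$ & $d(e,n)$\\ \hline
$(0,2m-1)$ & $\OO\oplus\OO$ & $3$ & $4$ & $(m+1)(m+2)$ & $3m^2+4m+1$\\
$(0,2m)$ & null correlation & $8$ & $1$ & $(m+1)(m+2)-1$ & $3m^2+4m+8$\\
$(-1,2m)$ & $\OO\oplus\OO(-1)$ & $3$ & $6$ & $(m+2)^2$ & $3m^2+7m+2$
\end{tabular}
\end{center}
In each row, $d(e,n)$ is the value of \eqref{E:count} for $a=m-1$, when $F$ is
as indicated and $\Pi$ is arbitrary.

\begin{proposition}
\label{P:lower}
For large $n$, the bundles $E$ having a plane of order $m-1$ for which $F$ is
as in the table form an irreducible subset of $\frakM(e,n)$ of dimension
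$d(e,n)$.
\end{proposition}

\begin{proof}
Let $a=m-1$. Start with $F$ as in the table, a plane $\Pi$, and a section
$\tau$ with finitely many zeros. Put $E''=F(-1)$, and let $E'\subset F$ be the
preimage of the image of $\tau$. Then $E'$ is reflexive. The sheaf $E'_\Pi$
surjects onto $\OO_\Pi(e-a-1)$, with kernel of rank $1$ and degree $a$,
so \eqref{E:split} holds. Hence the data $(F,\Pi,[\tau],[\tau'])$ form an
irreducible variety, of dimension $d(e,n)+\dim\Aut F-1$.

We claim that general data give a locally free sheaf $E$. A general $\tau$ has
simple zeros, since $F_\Pi(a+1-e)$ is globally generated. A general $\tau'$
has a nonzero constant as its second component in \eqref{E:split}, so it
vanishes nowhere. Thus only the zeros of $\tau$ need attention. Near one of
them, choose coordinates $\ell,u,v$ with $\Pi=\{\ell=0\}$ and a basis
$s_1,s_2$ of $E''$ such that $E'$ is generated by $s_1$, $s_2$, and
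$s_3:=(us_1+vs_2)/\ell$. Then $(E'_\Pi)^{\vee\vee}$ has a basis
$\epsilon,s_3$ with $s_1=v\epsilon$ and $s_2=-u\epsilon$. Up to a unit,
$\tau'=s_3+g\epsilon$, and $g$ is a unit if $\tau'$ is general. Away from the
origin, $E$ is generated by $E'$ and
\[
  f_1:=(vs_3+gs_1)/\ell,\qquad f_2:=(us_3-gs_2)/\ell.
\]
We have $gs_3=uf_1-vf_2$, $gs_1=\ell f_1-vs_3$, and $gs_2=us_3-\ell f_2$.
So $f_1,f_2$ is a basis of the reflexive sheaf $E$, which proves the claim.

The sheaves $E''$, $E'/E''$, and $E/E'\subseteq\OO_\Pi(e-a)$ have no nonzero
sections, so $E$ is stable. The plane $\Pi$ has order $a$, and the procedure
of Section~\ref{S:planes} recovers $E'$ and $E''$. By \eqref{E:F}, $c_2(E)=n$.
For large $n$, Lemma~\ref{L:order} shows that $\Pi$ is the only plane of order
$a$. So the data giving a fixed $E$ form one orbit of $(\Aut F)/k^\times$, and
equality holds in the count \eqref{E:count}.
\end{proof}

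\section{Dimension: upper bound}
\label{S:upper}

By \eqref{E:sum}, we must bound the $q_j$. The results of
Section~\ref{S:restriction} say that they drop by at least $3$ at each step
until the cohomology is killed by a quadric. So we first study that situation.
Define
\[
  b(E):=n-2a(E),\qquad T(j):=\max(2n-3j,\;n-j).
\]
Then $0\le b(E)\le n$.

\subsection{Cohomology killed by a quadric}

\begin{lemma}
\label{L:double plane}
Let $\Pi$ be a plane of order $a\ge1$, let $b=n-2a$, and let $\Sigma$ be the
double plane $2\Pi$. For $j\ge3$,
\[
  h^0(G_\Sigma(2-j))-h^0(G_\Sigma(1-j))\le\max(0,\;T(j)-b/2)+O(1).
\]
\end{lemma}

\begin{proof}
Let $\calL:=E''/E(-2)\subset E_\Sigma$. The chain
$E(-2)\subset E'(-1)\subset E''$ and \eqref{E:split} give an exact sequence
\begin{equation}
\label{E:L}
  0\to\OO_\Pi(a-1)\to\calL\to\calI_Z(a)\to0
\end{equation}
with $Z$ finite. On the complement $U\subseteq\Sigma$ of a finite set, $\calL$
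is a line subbundle of $E_\Sigma$ extending $\OO_\Pi(a)\subset E_\Pi$.
Sections of $\calL(i)$ over $U$ extend to $\Sigma$, because
$E_\Sigma/\calL=E/E''$ has no nonzero subsheaf of finite length.

We first compare $G_\Sigma$ with $\calL$. On $U$, the bundle $G$ has a
filtration with successive quotients $\calL^2(-e)$, $\OO$, $\calL^{-2}(e)$.
After a negative twist, the last two have no nonzero sections. Write
$\calL|_U=\calT(a)$. The line bundle $\calT$ is trivial on $U\cap\Pi$, so it
is given by a class $\theta\in H^1(U\cap\Pi,\OO(-1))$. A form $f$ of degree
$d$ on $\Pi$ lifts to a section of $\calT^r(d)$ if and only if $r f\theta=0$,
and the sections restricting to zero on $\Pi$ are those of $\OO_\Pi(d-1)$.
Hence $h^0(\calT^2(d))=h^0(\calT(d))$, and
\[
  h^0(G_\Sigma(2-j))=h^0(\calL(d-a)),\qquad\text{where } d:=2a+2-e-j.
\]
We may assume that $d\ge0$. By \eqref{E:L}, the quantity to be bounded equals
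$2d+1-\gamma(d)$, where
\[
  \gamma(d):=d+1-h^0(\calI_Z(d))+h^0(\calI_Z(d-1)).
\]
For a general plane $H$ we have $h^0(\calL_H(d-a))=2d+1$. So $\gamma(d)$ is
the dimension of the cokernel of $H^0(\calL(d-a))\to H^0(\calL_H(d-a))$.

We next bound $\gamma$ from below. The bundle $E''_H\subset E_H$ is moderate
and has $c_2=b$. Also $h^2(E''_H(-4))\le h^0(E_H(4))=O(1)$, by Serre duality
and (F1). Hence $h^1(E''_H(-4))=b+O(1)$. By Lemma~\ref{L:growth}(a), the
numbers $h^1(E''_H(-i))$ for $i\ge4$ decrease strictly until they reach $0$.
By Serre duality, there is an absolute integer constant $C\ge2$ such that
$H^1(E''_H(i))=0$ for $i\ge b+C$. For these $i$, the lower map in the
commutative square
\[
\begin{array}{ccc}
  H^0(\calL(i)) & \longrightarrow & H^1(E(i-2))\\
  \downarrow & & \downarrow\\
  H^0(\calL_H(i)) & \longrightarrow & H^1(E_H(i-2))
\end{array}
\]
is surjective. Comparing the cokernels of the vertical maps, and using
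Lemmas \ref{L:duality} and~\ref{L:order}, we get
$\gamma(a+i)\ge\nu_{i+1+e}\ge a-i$.

Finally, $\gamma$ is the Hilbert function of a graded quotient of a polynomial
ring in two variables, so $\gamma(d)\ge\min(d+1,\gamma(d'))$ whenever
$0\le d\le d'$. Thus $\gamma(d)\ge\min(d+1,\;2a-d,\;a-b-C)$ for all $d\ge0$,
and
\[
  2d+1-\gamma(d)\le\max\bigl(n-j-b,\;\; 2n-3j-2b,\;\;
  \tfrac32n-2j-\tfrac12b\bigr)+O(1).
\]
Each of the three terms is at most $T(j)-b/2$, since $\frac32n-2j$ is the
average of $2n-3j$ and $n-j$.
\end{proof}

\begin{proposition}
\label{P:quadric}
Suppose that $j_0\ge8$ and that a nonzero quadratic form $Q$ kills
$H^1(G(-j_0))$. Then for all $j\ge j_0$,
\[
  q_j\le\max\bigl(0,\;n-2j,\;T(j)-b(E)/2\bigr)+O(1).
\]
\end{proposition}

\begin{proof}
Let $\Sigma$ be the surface $Q=0$. Multiplication by a general linear form is
injective in the degrees concerned, so $Q$ kills $H^1(G(-j))$ for all
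$j\ge j_0$. Thus $H^1(G(-j))\simeq H^0(G_\Sigma(2-j))$, and we may assume that
this space is nonzero. If $\Sigma$ is a double plane, that plane then has
order at least $1$, and Lemma~\ref{L:double plane} applies.

In the other cases let $C=\Sigma\cap H$ for a general plane $H$. The kernel of
$Q$ on $H^1(G_H(-j))$ is $H^0(G_C(2-j))$, so $q_j\le h^0(G_C(2-j))$.

If $\Sigma$ is a union of distinct planes, of orders $a_1$ and $a_2$, this
gives
\[
  q_j\le\max(0,2a_1-j)+\max(0,2a_2-j)+O(1).
\]
Here $2a_r-j\le n-j-b(E)$ for $r=1,2$, and $2a_1+2a_2-2j\le n-2j+O(1)$ by
Lemma~\ref{L:order}.

Suppose that $\Sigma$ is a smooth quadric or a cone over a smooth conic.
A nonzero section of $G_\Sigma(2-j)$ is a traceless map
$E_\Sigma\to E_\Sigma(2-j)$ whose determinant lies in
$H^0(\OO_\Sigma(4-2j))=0$. So it is nilpotent. Its kernel $\calL$ is reflexive
of rank $1$, and it induces a nonzero map $E_\Sigma/\calL\to\calL(2-j)$.
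Hence the divisor class of $\calL^2(2-j-e)$ is effective. On a smooth quadric,
this forces both entries of the bidegree of $\calL$ to be at least $2$, so
$H^1(\calL(-2))=0$. On the cone, every reflexive sheaf of rank $1$ has
$H^1=0$. In both cases, $H^0(\calL(-1))\to H^0(\calL_C(-1))$ is surjective.
Let $\alpha=\deg\calL_C$, which is positive. Since $H^0(E_C(-1))$ injects into
$H^1(E_H(-3))$, we obtain $\alpha-1\le\nu_3\le n/2$. The bundle $G_C$ on
$C\simeq\PP^1$ is filtered by line bundles of degrees $0$ and
$\pm(2\alpha-2e)$, so
\[
  q_j\le\max(0,2\alpha-2j)+O(1)\le\max(0,n-2j)+O(1).\qedhere
\]
\end{proof}

\subsection{Tangent spaces}

\begin{theorem}
\label{T:tangent}
The tangent space of $\frakM(e,n)$ at any point $E$ has dimension at most
\[
  \frac34n^2-\frac1{18}\,b(E)\,n+O(n).
\]
\end{theorem}

\begin{proof}
Let $j_0$ be the least $j\ge8$ such that $q_j\le1$ or $q_{j-1}-q_j\le2$.
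By Lemma~\ref{L:duality},
\[
  q_j\le2n-3j+O(1)\qquad\text{for }4\le j\le j_0.
\]
In particular, $j_0\le\frac23n+O(1)$. If $q_{j_0}\ge2$, apply
Lemma~\ref{L:growth}(b) to the image of $H^1(G(-j_0))$ in $H^1(G_H(-j_0))$,
and then Lemma~\ref{L:lifting}. We find that a nonzero quadratic form kills
$H^1(G(-j_0))$, so the bound of Proposition~\ref{P:quadric} holds for all
$j\ge j_0$. If $q_{j_0}\le1$, that bound holds trivially.

Write $b=b(E)$. We have shown that $q_j\le T(j)+O(1)$ for
$4\le j\le\frac23n$, and that $q_j\le\max(0,n-j-b/2)+O(1)$ for
$j>\frac23n$, apart from $O(1)$ values of $j$, each contributing $O(n)$.
Only $O(n)$ of the $q_j$ with $j\ge4$ are nonzero, by
Lemma~\ref{L:growth}(a). Therefore
\[
  \sum_{j\ge4}q_j\le\int_0^nT(t)\,dt-\int_0^{n/3}\min(t,b/2)\,dt+O(n).
\]
The first integral equals $\frac34n^2$. The second is at least $bn/18$, since
$\min(t,b/2)\ge bt/n$ on its range. Now use \eqref{E:sum}.
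\end{proof}

\section{The largest component}
\label{S:largest}

\begin{lemma}
\label{L:maximal order}
For large $n$, the bundles with $a(E)=m-1$ that are not in the family of
Proposition~\ref{P:lower} form a set of dimension less than $d(e,n)$.
\end{lemma}

\begin{proof}
Let $\Pi$ have order $m-1$. If $(e,n)$ is $(0,2m-1)$ or $(-1,2m)$, then
$c_2(F)=0$ by \eqref{E:F}, so $F\simeq\OO\oplus\OO(e)$ by (F3). In these cases
the set is empty.

Let $(e,n)=(0,2m)$, so $c_2(F)=1$, and suppose that $F$ is not a null
correlation bundle. By (F3), $F$ is an extension of the ideal sheaf $\calI_Y$
of a line by $\OO$. The extension class is a nonzero element of
$\Ext^1(\calI_Y,\OO)\simeq H^0(\OO_Y(2))$. Its divisor $D\subset Y$ determines
$F$, and $F$ fails to be locally free exactly at the points of $D$. These
points lie on $\Pi$, since $F$ agrees with $E(1)$ outside $\Pi$.
Also $\dim\Aut F=2$.

If $Y\not\subset\Pi$, then $D$ is twice the point $Y\cap\Pi$, so the pairs
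$(F,\Pi)$ depend on $7$ parameters. The bundle $(F_\Pi)^{\vee\vee}$ has $\OO$
as a saturated subsheaf, so $h\le(m+1)(m+2)$. Then \eqref{E:count} is at most
$3m^2+4m+7$.

If $Y\subset\Pi$, the pairs again depend on $7$ parameters. This time
$\OO(1)$ is a saturated subsheaf of $(F_\Pi)^{\vee\vee}$, so
$h\le(m+1)(m+2)+1$, and \eqref{E:count} is at most $3m^2+4m+8$. We must save
one more parameter. This is immediate for nonreduced $D$, so let $D$ be
reduced. Write $E'/E''=\calI_X(-m)$ with $X$ finite.
By \eqref{E:unstable}, $\chi(E')$ depends only on $n$. When $F$ is a null
correlation bundle, $\chi(F(-1))=-1$ and $X$ is empty. In the present case
$\chi(F(-1))=0$, so $X$ has length $1$. Hence at one of the two points of $D$,
the section $\tau$ of $(F_\Pi)^{\vee\vee}(m)$ lies in the proper subsheaf
$F_\Pi(m)$. For large $m$ the former sheaf is globally generated, so this is a
nontrivial condition on $\tau$.
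\end{proof}

\begin{theorem}
\label{T:main}
For all sufficiently large $m$,
\begin{align*}
  \dim\frakM(0,2m-1)&=3m^2+4m+1,\\
  \dim\frakM(0,2m)&=3m^2+4m+8,\\
  \dim\frakM(-1,2m)&=3m^2+7m+2.
\end{align*}
In each case, the closure of the family in Proposition~\ref{P:lower} is the
only irreducible component of maximal dimension.
\end{theorem}

\begin{proof}
Let $\mathfrak Z$ be an irreducible component of dimension at least $d(e,n)$;
one exists by Proposition~\ref{P:lower}. The function $a(E)$ is constructible,
so it has a constant value $a\le m-1$ on a dense open subset of $\mathfrak Z$.
Since $d(e,n)\ge\frac34n^2$, Theorem~\ref{T:tangent} shows that $n-2a=O(1)$.

By \eqref{E:F} and (F2), the pairs $(F,\Pi)$ attached to these bundles lie in
a bounded family that does not depend on $n$. So do the bundles
$(F_\Pi)^{\vee\vee}$. By \eqref{E:count} and Riemann--Roch,
$\dim\mathfrak Z\le\Delta(a)+O(1)$, where
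\[
  \Delta(a):=\binom{a+3-e}{2}+\binom{a+3}{2}+\binom{2a+3-e}{2}.
\]
On the other hand, $d(e,n)=\Delta(m-1)+O(1)$. The function $\Delta$ is
increasing, and $\Delta(m-1)-\Delta(m-2)=6m+O(1)$. So for large $m$ we must
have $a=m-1$. By Lemma~\ref{L:maximal order}, the general point of
$\mathfrak Z$ then belongs to the family of Proposition~\ref{P:lower}, which
is irreducible of dimension $d(e,n)$.
\end{proof}

\begin{remark}
We have not computed how large $m$ must be. Some restriction is needed:
$\frakM(0,4)$ has dimension at least $29$ by deformation theory, whereas
$d(0,4)=28$.
\end{remark}

\begin{question}
Do the three formulas of Theorem~\ref{T:main} hold for every $m\ge3$?
\end{question}

\end{document}
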